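\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CB}{\mathcal B}
\newcommand{\X}{\mathsf X}
\newcommand{\oPhi}{\mathring\Phi}
\newcommand{\obPhi}{\mathring{\bar\Phi}}

\begin{document}

\title{Kinetic generation of the KPZ nonlinearity\\ by quenched disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an elastic line driven through a weak random environment according to the quenched Edwards--Wilkinson equation. This equation contains no term depending on the slope, but physicists have long predicted that the disorder can generate one. We prove that it does. For disorder of strength $\eps^{1/6}$, the fluctuations at length scale $\eps^{-1}$ converge to the Cole--Hopf solution of the KPZ equation, with an explicit coupling constant which is strictly positive for all large enough driving forces.

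The exponent is sharp: for disorder of strength $\eps^\alpha$ with $\alpha>1/6$ the limit is the stochastic heat equation. This was previously known for $\alpha\ge 1/2$ and Gaussian disorder. Our environment need not be Gaussian.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let the graph of $x\mapsto u(t,x)$ represent an elastic line in the plane, pushed upwards by a constant force $F>0$ through a frozen field of impurities. The standard description of its motion is the \emph{quenched Edwards--Wilkinson (qEW) equation}
\begin{equation}\label{eq:qEW}
\partial_t u=\partial_x^2u+F+\eps^\alpha\,\eta_\eps\bigl(u(t,x),x\bigr)\;,
\end{equation}
where $\eps$ is small and $\alpha>0$ measures how weak the disorder is. The environment $\eta_\eps$ and the solution have period $\eps^{-1}$ in $x$, and $\eta_\eps$ is a periodic version of a fixed random field $\eta$.

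\begin{assumption}\label{ass}
The field $\eta(y,x)$ on $\R^2$ is smooth, stationary and centred, and there is $R\ge1$ such that the following holds.
\begin{enumerate}
\item The supremum of any derivative of $\eta$ over a unit ball has moments of all orders.
\item The restrictions of $\eta$ to two closed sets at distance at least $R$ are independent.
\item The field $\eta(y,-x)$ has the same law as $\eta(y,x)$, and the covariance $C(z)=\E\,\eta(z)\eta(0)$ satisfies $\int C>0$.
\item For small $\eps$, the field $\eta_\eps$ is stationary and $\eps^{-1}$-periodic in $x$, satisfies 2.\ for periodic sets, and has the same law as $\eta$ on the strip $\{|x|\le (2\eps)^{-1}-R\}$.
\end{enumerate}
\end{assumption}

Examples are obtained by convolving a white noise or a Poisson point process with a compactly supported smooth kernel, even in $x$ and of non-zero integral, and subtracting the mean. Since $\eta_\eps$ almost surely grows sublinearly in $y$, equation \eqref{eq:qEW} has a unique global solution for every continuous initial state.

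Without disorder, \eqref{eq:qEW} is linear and the speed of a straight line does not depend on its slope. It is nevertheless a well-known prediction that, unless a statistical tilt symmetry forbids it, disorder makes the speed of a moving interface depend on the slope and so creates a KPZ term at large scales. This \emph{kinetic generation} of the nonlinearity is discussed in the review \cite{Kardar}, is measured numerically through the tilt dependence of the velocity \cite{ABS}, and has been derived by formal perturbation theory for several driven elastic systems \cite{SV,LDW}. We are not aware of a rigorous derivation of the KPZ equation from \eqref{eq:qEW} in any regime.

To state our result, let $G(t,x)=\mathbf 1_{t>0}(4\pi t)^{-1/2}e^{-x^2/4t}$ and set
\begin{equation}\label{eq:constants}
\lambda=\frac12\iint x^2G(t,x)\,\partial_y^3C(Ft,x)\,dx\,dt\;,\qquad
b=\iint G(t,x)\,\partial_yC(Ft,x)\,dx\,dt\;,
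\end{equation}
as well as $\sigma^2=F^{-1}\int C$. Given a function $h^0_\eps$ on $\T=\R/\mathbf Z$ and a velocity $V_\eps$, we start \eqref{eq:qEW} from $u(0,x)=\eps^{\alpha-1/2}h_\eps^0(\eps x)$ and define
\begin{equation}\label{eq:h}
h_\eps(t,x)=\eps^{1/2-\alpha}\bigl(u(\eps^{-2}t,\eps^{-1}x)-V_\eps\,\eps^{-2}t\bigr)\;.
\end{equation}
Our main result follows from the stronger approximation statement in Theorem~\ref{thm:main} below.

\begin{theorem}\label{thm:KPZ}
Let Assumption~\ref{ass} hold and let $\alpha=\frac16$. There are deterministic velocities $V_\eps=F+\eps^{2\alpha}(b+o(1))$ such that, whenever $h^0_\eps\to h^0$ in $\mathcal C(\T)$, the functions $h_\eps$ converge in law, locally uniformly on $\R_+\times\T$, to the Cole--Hopf solution of
\begin{equation}\label{eq:KPZ}
\partial_th=\partial_x^2h+\lambda(\partial_xh)^2+\sigma\xi\;,\qquad h(0,\cdot)=h^0\;,
\end{equation}
where $\xi$ is space-time white noise. Moreover, $\lambda=6F^{-3}\,\E|\partial_x\eta(0)|^2+O(F^{-4})$ as $F\to\infty$. For every environment, $\lambda$ is strictly positive for all large $F$ and vanishes at most on a discrete subset of $(0,\infty)$.
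\end{theorem}

Formally, a line of slope $p$ moves at speed $F+\eps^{2\alpha}\iint G(t,x)\,\partial_yC(Ft+px,x)\,dx\,dt$ to second order in the disorder, and $\eps^{2\alpha}\lambda$ is the coefficient of $p^2$. A formula of this type appears in \cite{SV}. It gives $\lambda=0$ for disorder that is white in $x$, as tilt symmetry requires. Our second result shows that the nonlinearity is invisible when the disorder is any weaker.

\begin{theorem}\label{thm:EW}
For $\alpha>\frac16$, the convergence statement of Theorem~\ref{thm:KPZ} holds with \eqref{eq:KPZ} replaced by the stochastic heat equation $\partial_th=\partial_x^2h+\sigma\xi$.
\end{theorem}

The closest earlier work is that of Gerasimovi\v cs, Hairer and Matetski \cite[Sec.~1.1]{GHM}, who obtained the stochastic heat equation from \eqref{eq:qEW} for Gaussian disorder and $\alpha\ge\frac12$. They also obtained the KPZ equation for quenched models whose equation of motion already contains a quadratic term in the slope. Such a term, or a corresponding asymmetry, is likewise built into the models in the weak universality results \cite{BG,HQ,HS,HX}. Other rigorous work on driven interfaces in quenched media, such as \cite{DDS,BT,DS,AC,FI}, concerns pinning, positivity of the speed and homogenisation.

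Our theorems concern weak disorder in a periodic domain. We do not address convergence to the KPZ fixed point at fixed disorder strength.

\subsection{The height as a time variable}

The function \eqref{eq:h} solves, up to a constant on the right-hand side,
\[
\partial_th_\eps=\partial_x^2h_\eps+\eps^{-3/2}\eta_\eps\bigl(V_\eps\eps^{-2}t+\eps^{\alpha-1/2}h_\eps,\ \eps^{-1}x\bigr)\;.
\]
The point of view of \cite{GHM} is that this is a space-time noise whose time variable is shifted by the solution. There, the noise is expanded in the increments of the shift, which is possible when $\alpha\ge\frac12$. For $\alpha=\frac16$ the shift is of order $\eps^{-1/3}$ correlation lengths, so this expansion is not available.

We take the shifted time itself as the independent variable. Let $F=1$ and $\delta=\eps^\alpha$, and write the time at which the line reaches height $y$ above $x$ as $y-\delta W(y,x)$. Renaming $y$ as $t$ and setting $\CL=\partial_t-\partial_x^2$, this classical hodograph transform turns \eqref{eq:qEW} into
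\begin{equation}\label{eq:N}
\CL W=\CN[W]\;,\qquad
\CN[W]:=\eta_\eps-\delta\,\eta_\eps\,\partial_tW+\delta\,\partial_t\Bigl(\frac{(\partial_xW)^2}{1-\delta\,\partial_tW}\Bigr)\;.
\end{equation}
The noise no longer depends on the solution. The price is that \eqref{eq:N} contains $\partial_t^2W$ and is not a parabolic evolution equation in $t$. We never solve it. We construct an approximate solution, and the comparison principle for \eqref{eq:qEW} does the rest.

\subsection{Freezing the large scales}

One step of the construction parallels the main idea of \cite[Sec.~1.3, 7.2]{GHM}. When a random object has to be evaluated at a quantity depending on the solution, one freezes that quantity into a deterministic parameter. One then proves moment bounds for each value of the parameter, uses stationarity to control the expectations, and makes the bounds uniform by expanding in a basis. Only then is the solution inserted. In \cite{GHM} the parameter is the shift. Here it is the whole large-scale part $\varphi$ of the interface. As in \cite{HQ,GHM}, small prefactors are counted as a gain of regularity: each power of $\delta$ is worth $\frac16$ of a derivative.

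The random object that we freeze is the \emph{effective force} $\Phi_j[\varphi]$ obtained by solving for all scales below $2^j$. This object and its recursion are those of Duch \cite{Duch}, see also Kupiainen \cite{Kup}, and the order of our induction is Polchinski's \cite{Pol}. The main theorem of \cite{Duch} is for semilinear equations with additive noise and does not cover \eqref{eq:N}, so we prove the bounds we need directly. They show that, up to constants and an error smaller by a power of the scale, the effective force of \eqref{eq:N} agrees with that of $\CL k=\eta_\eps+\lambda\delta^3(\partial_xk)^2$. The convergence of the latter equation, due to Hairer and Shen \cite{HS}, is the only result on singular SPDEs that we use.

\subsection{Outline of the paper}

Section~\ref{sec:arrival} shows that an approximate solution of \eqref{eq:N} controls the solution of \eqref{eq:qEW}. Section~\ref{sec:force} defines the effective forces and contains the probabilistic estimates. In Section~\ref{sec:approx} we use them to construct approximate solutions, and in Section~\ref{sec:conv} we prove the theorems. The constants \eqref{eq:constants} are computed in Appendix~\ref{app:const}, and Appendix~\ref{app:index} lists the main symbols.

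\subsection{Notation and definitions}

Replacing $u$ by $u/F$ and $\eta(y,x)$ by $F^{-1}\eta(Fy,x)$ preserves Assumption~\ref{ass}, with a new $R$. It changes $(h,\lambda,b,\sigma)$ into $(h/F,F\lambda,b/F,\sigma/F)$. We may and do assume that $F=1$, except in Lemma~\ref{lem:sign}.

For $z=(t,x)$ let $\|z\|_\s=\max\{|t|^{1/2},|x|\}$. We write $Q(z,\ell)$ for the closed ball of radius $\ell$ in this metric and $Q^-(z,\ell)$ for its part in the past of $z$. The parabolic H\"older spaces are denoted by $\mathcal C_\s^\gamma$. For a multi-index $\beta$ we set $|\beta|=\beta_0+\beta_1$ and $|\beta|_\s=2\beta_0+\beta_1$. The set $\CB^r$ consists of the smooth functions supported in $Q(0,1)$ with $\mathcal C^r$ norm at most $1$, and
\[
\psi_z^j(t',x')=2^{-3j}\psi\bigl(4^{-j}(t'-t),\,2^{-j}(x'-x)\bigr)\;.
\]
For smooth $\varphi$ we use the seminorms
\[
[\varphi]_{j,r;Q}=\max_{1\le|\beta|\le r}2^{j(|\beta|_\s-1/2)}\sup_Q|\partial^\beta\varphi|\;,
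\]
omitting $Q$ when $Q=\R^2$. Note that $[\varphi]_{i,r}\le2^{-(j-i)/2}[\varphi]_{j,r}$ for $i\le j$. Finally, $\X(t,x)=x$. Constants implicit in $\lesssim$ and $O(\cdot)$ are deterministic and do not depend on $\eps$, on the scales $i,j$, or on the base point.

\section{Arrival times}\label{sec:arrival}

The qEW equation is not invariant under vertical shifts of $u$, but it is invariant under shifts of time. Errors should therefore be measured in time.

\begin{lemma}\label{lem:comparison}
Let $I$ be a compact interval and let $W$ be smooth on $I\times\R$ and $\eps^{-1}$-periodic in $x$, with $\delta|\partial_tW|\le\frac12$. Set $T(y,x)=y-\delta W(y,x)$, and let $u$ solve \eqref{eq:qEW} with $u(0,\cdot)$ taking values in $I$. Assume that $t_0,\theta>0$ and a piecewise constant function $e\colon[0,t_0]\to\R_+$ satisfy:
\begin{enumerate}
\item $T(I,x)\supset[-\theta,t_0+\theta]$ for every $x$;
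\item $\delta\,|\CL W-\CN[W]|(y,x)\le e(t)$ whenever $|T(y,x)-t|\le\theta$;
\item $\sup_x|T(u(0,x),x)|+\int_0^{t_0}e\le\theta$.
\end{enumerate}
Then $u(t,x)\in I$ and $|T(u(t,x),x)-t|\le\theta$ for all $t\in[0,t_0]$ and all $x$.
\end{lemma}

\begin{proof}
Let $U(\cdot,x)$ be the inverse of the increasing function $T(\cdot,x)$. Differentiating $T(U(t,x),x)=t$ gives $T_yU_t=1$ and $-T_yU_{xx}=T_{xx}-\partial_y(T_x^2/T_y)$, where $T$ is evaluated at $(U,x)$. Hence
\begin{align*}
T_y\bigl(U_t-U_{xx}-1-\delta\eta_\eps(U,x)\bigr)
&=1+T_{xx}-\partial_y(T_x^2/T_y)-(1+\delta\eta_\eps)T_y\\
&=\delta\,\bigl(\CL W-\CN[W]\bigr)(U,x)\;.
\end{align*}
Put $s_\pm(t)=t\pm\bigl(\sup_x|T(u(0,x),x)|+\int_0^te\bigr)$ and $u_\pm(t,x)=U(s_\pm(t),x)$. Then
\[
\partial_tu_\pm-\partial_x^2u_\pm-1-\delta\eta_\eps(u_\pm,x)
=\Bigl(\pm e(t)+\delta\bigl(\CL W-\CN[W]\bigr)(u_\pm,x)\Bigr)U_t(s_\pm(t),x)\;.
\]
Since $U_t>0$ and $|s_\pm(t)-t|\le\theta$, the function $u_+$ is a supersolution and $u_-$ is a subsolution. They enclose $u$ at time $0$, hence at all times $t\le t_0$. Applying $T$ gives the claim.
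\end{proof}

\section{The effective force}\label{sec:force}

In this section $\delta$ is a formal variable and we work with the non-periodic field $\eta$. We fix an integer $M\ge3$ and an exponent $\rho\in(\frac16,\frac15)$.

\subsection{Definition}

We shall look for $W$ in the form $\delta c\,t+w$, where $c$ is a constant with $|c|\le|b|+1$. All bounds in this section are uniform in $c$. The two forces to be compared are
\begin{equation}\label{eq:Phi}
\Phi[w]=\eta-\delta\eta\,(\delta c+\partial_tw)+\delta\,\partial_t\Bigl(\frac{(\partial_xw)^2}{1-\delta^2c-\delta\,\partial_tw}\Bigr)\;,\qquad
\bar\Phi[w]=\eta+\bar\lambda\,\delta^3(\partial_xw)^2\;,
\end{equation}
with $\bar\lambda\in\{0,\lambda\}$. Every definition made below for $\Phi$ is also made for $\bar\Phi$ and is then marked with a bar. In both cases the coefficient of $\delta^0$ is $\eta$. The coefficient of $\delta^n$ is a polynomial of degree at most $n+1$ in $\eta$ and the derivatives of $w$ of order one and two.

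Let $0\le\chi\le1$ be smooth, even in $x$, supported in $Q(0,1)$ and equal to $1$ on $Q(0,\frac12)$. Set
\[
K_j(t,x)=\chi(4^{-j}t,2^{-j}x)\,G(t,x)\;,\qquad G_0=K_0\;,\qquad G_j=K_j-K_{j-1}\quad(j\ge1)\;.
\]
Then $\CL(K_j*f)=f-\Psi_j*f$ for a smooth kernel $\Psi_j$. By scaling, for $j\ge1$,
\begin{equation}\label{eq:kernels}
\partial^\beta G_j*f(z)=2^{j(2-|\beta|_\s)}\langle f,\psi^j_z\rangle\;,\qquad
\partial^\beta \Psi_j*f(z)=2^{-j|\beta|_\s}\langle f,\tilde\psi^j_z\rangle\;,
\end{equation}
where $\psi,\tilde\psi$ are smooth, depend only on $\beta$, and are supported in $Q^-(0,1)$.

The \emph{effective force} at scale $2^j$ is the formal power series $\Phi_j[\varphi]=\sum_n\delta^n\Phi^n_j[\varphi]$ solving
\begin{equation}\label{eq:def}
\Phi_j[\varphi]=\Phi\bigl[\varphi+K_j*\Phi_j[\varphi]\bigr]\;.
\end{equation}
The coefficient of $\delta^n$ on the right involves only $\Phi^0_j=\eta,\dots,\Phi_j^{n-1}$. Thus \eqref{eq:def} has a unique solution for every smooth $\varphi$, and also when $\varphi$ is itself a formal series. Uniqueness gives
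\begin{equation}\label{eq:semigroup}
\Phi_j[\varphi]=\Phi_i\bigl[\varphi+(K_j-K_i)*\Phi_j[\varphi]\bigr]\;,\qquad i\le j\;.
\end{equation}
By induction on $n$, we can write $\Phi^n_j[\varphi]=\sum_{m=0}^{n+1}\Phi_j^{n,m}(\varphi,\dots,\varphi)$ for symmetric $m$-linear maps $\Phi^{n,m}_j$. For $n\le M$ they have the following properties.
\begin{enumerate}
\item[(P1)] They vanish if one argument is constant. They commute with translations and with the reflection $x\mapsto-x$, acting jointly on $\eta$ and the arguments.
\item[(P2)] The value at $z$ is determined by $\eta$ and the arguments on $Q=Q^-(z,M2^j)$.
\item[(P3)] For $r\ge2M+2$ and $|\beta|\le2$, with a constant $C_j$ depending on $j$,
\[
|\partial^\beta\Phi^{n,m}_j(\varphi_1,\dots,\varphi_m)(z)|\le C_j\bigl(1+\|\eta\|_{\mathcal C^r(Q)}\bigr)^{M+1}\prod_s[\varphi_s]_{j,r;Q}\;.
\]
\end{enumerate}
Indeed, each order in $\delta$ adds at most one convolution with the integrable kernel $K_j$ and two derivatives.

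By stationarity $\E\Phi_j^{n,0}$ is a constant. We set $\oPhi_j^{n,0}=\Phi_j^{n,0}-\E\Phi_j^{n,0}$ and $\oPhi_j^{n,m}=\Phi_j^{n,m}$ for $m\ge1$, and define $\oPhi_j^n[\varphi]$ and $\oPhi_j[\varphi]$ accordingly. By (P1), we may replace $\Phi_j$ by $\oPhi_j$ inside the square brackets on the right of \eqref{eq:def} and \eqref{eq:semigroup}.

\subsection{Norms}

For an $m$-linear map $Y$ satisfying (P1) and (P2), let
\[
\|Y\|_{j,r,z}=\sup\bigl\{|\langle Y(\varphi_1,\dots,\varphi_m),\psi^j_z\rangle|\;:\;\psi\in\CB^r,\ [\varphi_s]_{j,r}\le1\bigr\}\;.
\]
This decreases with $r$, and its law does not depend on $z$. Because the supremum is taken for each realisation of $\eta$, the norm also controls $Y$ at random arguments. More precisely, for $\psi\in\CB^r$,
\begin{equation}\label{eq:local}
|\langle Y(\varphi_1,\dots,\varphi_m),\psi^j_z\rangle|\lesssim\|Y\|_{j,r,z}\prod_s[\varphi_s]_{j,r;Q}\;,\qquad Q=Q(z,(M+1)2^j)\;.
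\end{equation}
If $\psi$ is supported in $\{t\le0\}$, one may take $Q=Q^-(z,(M+1)2^j)$. To see this, extend $\varphi_s-\varphi_s(z)$ from the rectangle $Q$ to $\R^2$ with a comparable seminorm, and use (P1) and (P2).

A partition of unity shows that $\|Y\|_{j,r,z}$ and $\|Y\|_{j+1,r,z}$ are bounded by a constant times the sum of $\|Y\|_{j,r,z'}$ over boundedly many points $z'$ near $z$ in the grid $\Lambda_j=4^j\mathbf Z\times2^j\mathbf Z$. We use this without further mention.

\subsection{Moment bounds}

\begin{proposition}\label{prop:bounds}
There is $r\ge 2M+2$ such that for every $p\ge2$, all $n\le M$, $m\le n+1$ and $j\ge0$,
\begin{align}
\bigl\|\,\|\oPhi_j^{n,m}\|_{j,r,0}\bigr\|_{L^p}+\bigl\|\,\|\obPhi_j^{n,m}\|_{j,r,0}\bigr\|_{L^p}&\lesssim2^{j(n\rho-3/2)}\;,\label{eq:b1}\\
\bigl\|\,\|\oPhi_j^{n,m}-\obPhi_j^{n,m}\|_{j,r,0}\bigr\|_{L^p}&\lesssim2^{j(n\rho-5/3)}\qquad\text{if }\bar\lambda=\lambda\;.\label{eq:b2}
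\end{align}
Moreover, with the convention $\Phi_{-1}^{n,m}=\bar\Phi_{-1}^{n,m}=0$,
\begin{equation}\label{eq:b3}
|\E\Phi_j^{n,0}-\E\Phi_{j-1}^{n,0}|+|\E\bar\Phi_j^{n,0}-\E\bar\Phi_{j-1}^{n,0}|\lesssim2^{j(n\rho-3/2)}\;.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction over $(n,m)$, with $n$ increasing and, for fixed $n$, with $m$ decreasing. The value of $r$ grows by $3$ at each of the finitely many steps. Fix $(n,m)$, and assume the bounds for all earlier pairs, all $j$ and all $p$, with some $r\ge2M+2$.

Let $Y_j$ be one of $\Phi_j^{n,m}$, $\bar\Phi_j^{n,m}$ and $\Phi_j^{n,m}-\bar\Phi_j^{n,m}$. Set $a=n\rho-\frac32$ in the first two cases and $a=n\rho-\frac53$ in the third. For $n=0$ we only have to treat $Y_j=\eta$. For $n\ge1$ we have $a>-\frac32$. Write $Y_j=\sum_{i=0}^jD_i$ with $D_i=Y_i-Y_{i-1}$.

\smallskip
\emph{Step 1: each increment at its own scale.} We claim that
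\begin{equation}\label{eq:incr}
\bigl\|\,\|D_i\|_{i,r,0}\bigr\|_{L^p}\lesssim2^{ia}\;.
\end{equation}
For $i=0$ this is (P3). For $i\ge1$ we have $\Phi_i[\varphi]=\Phi_{i-1}[\varphi+G_i*\oPhi_i[\varphi]]$. So $\Phi_i^{n,m}-\Phi_{i-1}^{n,m}$ is a finite linear combination, with coefficients independent of $i$, of symmetrisations of the maps
\begin{equation}\label{eq:terms}
\Phi_{i-1}^{n_0,m_0}\bigl(\,\cdot\,,\dots,\,\cdot\,,\ G_i*\oPhi_i^{n_1,m_1},\dots,G_i*\oPhi_i^{n_l,m_l}\bigr)\;,
\end{equation}
where $l\ge1$, $n_0\ge1$ and $n_0+\dots+n_l=n$. For $s\ge1$ we have $n_s<n$. If $n_0=n$, then $n_s=m_s=0$ for all $s\ge1$, and so $m_0=m+l>m$. Hence the induction hypothesis applies to every factor in \eqref{eq:terms}.

By \eqref{eq:kernels}, the seminorm $[\,\cdot\,]_{i,r;Q}$ on $Q=Q(0,(M+1)2^i)$ of $G_i*\oPhi_i^{n_s,m_s}$, maximised over arguments of seminorm at most $1$, has $L^p$ norm at most a constant times
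\[
2^{-i/2}\,2^{2i}\,2^{i(n_s\rho-3/2)}=2^{in_s\rho}\;.
\]
Now \eqref{eq:local} and H\"older's inequality bound \eqref{eq:terms} by $2^{i(n\rho-3/2)}$. The same holds for $\bar\Phi$. For the difference, we replace the factors one at a time. Each resulting term contains one difference of factors, which gains $2^{-i/6}$ by \eqref{eq:b2}. This proves \eqref{eq:incr}. For $m=0$ it also gives \eqref{eq:b3}.

\smallskip
\emph{Step 2: fluctuations for frozen arguments.} Fix \emph{deterministic} $\varphi_s$ with $[\varphi_s]_{j,r}\le1$, and $\psi$ supported in $Q(0,2)$ with $\|\psi\|_{\mathcal C^r}\le1$. For $i\le j$, a partition of unity gives
\[
\psi^j_0=2^{-3(j-i)}\sum_z(\psi_{(z)})^i_z\;,
\]
where $z$ runs over $O(2^{3(j-i)})$ points of $\Lambda_i$ and each $\psi_{(z)}$ is a bounded multiple of an element of $\CB^r$. Put $Z_z=\langle D_i(\varphi_1,\dots,\varphi_m),(\psi_{(z)})_z^i\rangle$. By \eqref{eq:incr}, $\|Z_z\|_{L^p}\lesssim2^{ia}$.

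By (P2) and Assumption~\ref{ass}, the $Z_z$ split into boundedly many families of independent variables. The Marcinkiewicz--Zygmund inequality therefore gives
\[
\Bigl\|2^{-3(j-i)}\sum_z(Z_z-\E Z_z)\Bigr\|_{L^p}\lesssim2^{-3j/2}\,2^{i(a+3/2)}\;.
\]
Summing over $i\le j$, the centred version of $\langle Y_j(\varphi_1,\dots,\varphi_m),\psi_0^j\rangle$ has $L^p$ norm $O(2^{ja})$. For $n\ge1$ this uses $a>-\frac32$, and for $n=0$ only $i=0$ contributes.

\smallskip
\emph{Step 3: expectations for frozen arguments.} Let $m\ge1$, so that $n\ge1$. By (P1) and stationarity, $d_i=\E D_i(\X,\dots,\X)$ is a constant. Since $[\X]_{i,r}=2^{i/2}$, \eqref{eq:incr} gives
\begin{equation}\label{eq:d}
|d_i|\lesssim2^{i(a+m/2)}\;.
\end{equation}
On $Q=Q(z,(M+1)2^i)$, write $\varphi_s=\text{const}+\partial_x\varphi_s(z)\X+\tilde\varphi_s$. The second term has seminorm $[\,\cdot\,]_{i,r;Q}$ at most $2^{-(j-i)/2}$, and $[\tilde\varphi_s]_{i,r;Q}\lesssim2^{-3(j-i)/2}$. Hence, by \eqref{eq:local} and \eqref{eq:incr},
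\[
\E Z_z=d_i\Bigl\langle\prod_s\partial_x\varphi_s,\ (\psi_{(z)})^i_z\Bigr\rangle+O\bigl(2^{ia}\,2^{-(j-i)(m/2+1)}\bigr)\;.
\]
Here we also used \eqref{eq:d} and the fact that $\prod_s\partial_x\varphi_s$ varies by $O(2^{-jm/2-(j-i)})$ on $Q$. Since $a+\frac m2+1>0$, summing over $z$ and $i\le j$ yields
\[
\E\langle Y_j(\varphi_1,\dots,\varphi_m),\psi^j_0\rangle=\mu_j\Bigl\langle\prod_s\partial_x\varphi_s,\psi^j_0\Bigr\rangle+O(2^{ja})\;,\qquad
\mu_j=\sum_{i\le j}d_i=\E Y_j(\X,\dots,\X)\;.
\]
The right-hand side is $O(2^{ja})$ as soon as $|\mu_j|\lesssim2^{j(a+m/2)}$. We check this in three cases.
\begin{itemize}
\item If $m=1$, then $\mu_j=0$, because the reflection preserves the law of $\eta$ and changes the sign of $\X$.
\item If $a+\frac m2>0$, we sum \eqref{eq:d}. This covers all $m\ge3$.
\item What remains is $m=2$, with $n\le2$ for $\Phi$ and $\bar\Phi$, or $n\le3$ for their difference. Here $a+1<0$ because $\rho<\frac15$, and $\mu_j\to0$ by Lemma~\ref{lem:constants}. So $\mu_j=-\sum_{i>j}d_i$, and we sum \eqref{eq:d} again.
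\end{itemize}
The last case is where the value of $\lambda$ is determined.

\smallskip
\emph{Step 4: uniformity in the frozen arguments.} Let $\mathring Y_j$ be $Y_j$ if $m\ge1$ and $Y_j-\E Y_j$ if $m=0$. Steps 2 and 3 show that
\begin{equation}\label{eq:frozen}
\bigl\|\langle\mathring Y_j(\varphi_1,\dots,\varphi_m),\psi^j_0\rangle\bigr\|_{L^p}\lesssim2^{ja}\|\psi\|_{\mathcal C^r}\prod_s[\varphi_s]_{j,r}
\end{equation}
for deterministic $\varphi_s$ and $\psi$, with $\psi$ supported in $Q(0,2)$.

Now let $\psi\in\CB^{r+3}$ and $[\varphi_s]_{j,r+3}\le1$ be arbitrary. Multiply $2^{-j/2}(\varphi_s(4^jt,2^jx)-\varphi_s(0))$ by a fixed cutoff equal to $1$ on $Q(0,M+2)$. By (P1) and (P2) this does not affect the pairing. Expand the result in a real Fourier basis $(e_\omega)_{\omega\in\mathbf Z^2}$ of a large box. Expand $\psi$ in the same basis, and multiply this expansion by a fixed cutoff which is supported in $Q(0,2)$ and equal to $1$ on $Q(0,1)$.

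All the coefficients are $O((1+|\omega|)^{-r-3})$, while $\|e_\omega\|_{\mathcal C^r}\lesssim(1+|\omega|)^r$. The series converge in $\mathcal C^r$, so by (P3) they can be inserted into $\mathring Y_j$. Thus $\|\mathring Y_j\|_{j,r+3,0}$ is bounded by a weighted sum of absolute values of pairings with deterministic arguments. By \eqref{eq:frozen}, its $L^p$ norm is at most a constant times
\[
2^{ja}\Bigl(\sum_{\omega\in\mathbf Z^2}(1+|\omega|)^{-3}\Bigr)^{m+1}\lesssim2^{ja}\;.
\]
This completes the induction.
\end{proof}

\section{Construction of approximate solutions}\label{sec:approx}

From now on $\alpha\ge\frac16$ and $\delta=\eps^\alpha$, and $\eps$ is sufficiently small. We fix a smooth function $h^0$ on $\T$ and a time $t_\star>0$, and put
\[
\varphi_0(x)=\eps^{-1/2}h^0(\eps x)\;,\qquad\tau=\lceil(t_\star+1)\eps^{-2}\rceil\;.
\]
We take $\bar\lambda=\lambda$ if $\alpha=\frac16$ and $\bar\lambda=0$ if $\alpha>\frac16$. In both cases $\bar\lambda\delta^3=\bar\lambda\eps^{1/2}$. Let $k$ be the smooth solution of
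\begin{equation}\label{eq:k}
\CL k=\eta_\eps+\bar\lambda\eps^{1/2}(\partial_xk)^2\;,\qquad k(0,\cdot)=\varphi_0\;.
\end{equation}

\begin{theorem}[{\cite[Thm.~1.3]{HS}}]\label{thm:HS}
There are constants $v_\eps=O(\eps^{1/2})$, independent of $h^0$ and equal to zero if $\bar\lambda=0$, such that
\[
k_\eps(t,x)=\eps^{1/2}\bigl(k(\eps^{-2}t,\eps^{-1}x)-v_\eps\eps^{-2}t\bigr)
\]
converges in law in $\mathcal C^{2/5}_\s([0,t_\star+2]\times\T)$ to the Cole--Hopf solution of \eqref{eq:KPZ} with $\lambda$ replaced by $\bar\lambda$. For $\bar\lambda=0$ the limit is the solution of the stochastic heat equation.
\end{theorem}

The statement in \cite{HS} is normalised so that $R=1$ and $\int C=1$, which is achieved by rescaling $\eps$ and the height. Its hypotheses then follow from Assumption~\ref{ass}. The horizontal velocity appearing there vanishes because $C$ is even in $x$.

\subsection{Choice of the constants}

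Set $\kappa=\frac1{20}$ if $\alpha=\frac16$, and $\kappa=\min\{\frac1{20},\frac12(\alpha-\frac16)\}$ otherwise. Let
\[
\nu=\kappa/100\;,\qquad\rho=\tfrac16+\nu\;,\qquad M=\lceil2/\nu\rceil\;,
\]
and let $r$ be given by Proposition~\ref{prop:bounds}. We stop the recursion at the scale $L=2^J$ with $L\le\eps^{\kappa-1}<2L$, slightly below the period. Finally, let
\[
A=\eps^{-\kappa/8}\;,\qquad B=\eps^\nu AL^{1/2}\;,\qquad q=\delta\,\eps^{-\nu}AL^\rho\;.
\]
Here $A$ will bound the frozen field, $B$ is the size of the errors we can afford, and $q$ is the expansion parameter. Comparing exponents gives
\begin{equation}\label{eq:numbers}
q\le\eps^{\alpha-1/6+2\nu}\;,\qquad Aq^{M+1}\le\eps^3\;,\qquad
\eps^{-\nu}L^{1/2}\le B\le\eps^{3\kappa/8-1/2}\;,\qquad\eps^{2\kappa}L^{-2}\le4\eps^2\;.
\end{equation}
Define $\m=\sum_{n=1}^M\delta^n\E\Phi_J^{n,0}$, and similarly $\bar\m$. Note that $\m$ depends on $c$.

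\begin{lemma}\label{lem:c}
One can choose $c=c_\eps=b+o(1)$ such that $\m=\delta c$. Moreover, $\bar\m=o(\delta)$.
\end{lemma}

\begin{proof}
By \eqref{eq:b3} and $\delta L^\rho\le1$, for $n\ge2$ we have
\[
\delta^n|\E\Phi_J^{n,0}|\lesssim J\delta^n(1+L^{n\rho-3/2})\lesssim J\delta^2=o(\delta)\;,
\]
and likewise for $\bar\Phi$. By Lemma~\ref{lem:constants}, $\E\Phi_J^{1,0}\to b$, while $\bar\Phi^{1,0}_J=0$. Thus $\m/\delta=b+o(1)$ uniformly in $|c|\le|b|+1$. Since $\m$ is a polynomial in $c$, the intermediate value theorem applies.
\end{proof}

We fix this $c$ and build the effective forces from $\eta_\eps$ instead of $\eta$. For $j\le J$, the norms $\|\cdot\|_{j,r,z}$ involve the environment only in a ball of radius $O(L)=o(\eps^{-1})$. So their laws, and the constants $\E\Phi_j^{n,0}$, are unchanged. Let $\Omega_\eps$ be the event on which:
\begin{enumerate}
\item for $j\le J$, $n\le M$, $m\le n+1$ and all $z=(t,x)$ with $|t|\le2\tau$, each norm in \eqref{eq:b1} and (if $\alpha=\frac16$) in \eqref{eq:b2}, taken at $z$, is at most $\eps^{-\nu}$ times the corresponding right-hand side;
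\item $(1+\|\eta_\eps\|_{\mathcal C^r(\{|t|\le2\tau\})})^{M+1}\le\eps^{-\nu}$;
\item the norm of $k_\eps$ in $\mathcal C^{2/5}_\s([0,t_\star+2]\times\T)$ is at most $\eps^{-\nu}$.
\end{enumerate}
Then $\mathbf P(\Omega_\eps)\to1$. For the first two conditions this follows from Markov's inequality with large $p$ and a union bound over $O(J\eps^{-3})$ grid points. For the third it follows from Theorem~\ref{thm:HS}. The rest of this section is deterministic and takes place on $\Omega_\eps$.

\subsection{Adding the small scales}

Given a smooth function $\varphi$ with period $\eps^{-1}$ in $x$, define
\begin{equation}\label{eq:ansatz}
w=\varphi+K_J*\sum_{n=0}^M\delta^n\oPhi_J^n[\varphi]\;,\qquad W=\m\,t+w\;,\qquad f=\Psi_J*\sum_{n=0}^M\delta^n\oPhi^n_J[\varphi]\;.
\end{equation}
Define $\bar w$, $\bar W$ and $\bar f$ in the same way from $\bar\Phi$, using the \emph{same} $\varphi$.

\begin{lemma}\label{lem:ansatz}
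Let $0\le t_0\le\tau$ and assume that $[\varphi]_{J,r;\{t\le t_0\}}\le A$. Then, for $-\tau\le t\le t_0$,
\begin{gather}
|w-\varphi|+|\bar w-\varphi|\lesssim B\;,\qquad|\partial_tw|\lesssim A\;,\label{eq:a1}\\
|\partial^\beta f|\lesssim BL^{-2-|\beta|_\s}\ \text{ for each }\beta\;,\qquad|f-\bar f|\lesssim B\eps^2\;,\label{eq:a2}\\
\CL W-\CN[W]=\CL\varphi-f+O(\eps^3)\;,\qquad\CL\bar W-\bar\Phi[\bar W]=\CL\varphi-\bar f+O(\eps^3)\;.\label{eq:a3}
\end{gather}
\end{lemma}

\begin{proof}
Put $A_0=\eps^{-\nu}\le A$ and $A_n=Aq^n$ for $n\ge1$. By \eqref{eq:numbers}, $\sum_nA_n\lesssim BL^{-1/2}$. We claim that for $n\le M$, $0\le j\le J$, $\psi\in\CB^r$ supported in $\{t\le0\}$ and $|\beta|\le2$,
\begin{equation}\label{eq:claim}
\delta^n\bigl|\langle\oPhi_J^n[\varphi],\psi^j_z\rangle\bigr|\lesssim2^{-3j/2}A_n\;,\qquad\delta^n\bigl|\partial^\beta\oPhi^n_J[\varphi](z)\bigr|\lesssim A_n\;,
\end{equation}
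and the same for $\bar\Phi$. We prove this by induction on $n$, for points $z$ at times up to $t_0$. Each step only looks $O(L^2)$ units of time into the past, so we stay in the range $t\ge-2\tau$ covered by $\Omega_\eps$.

For $n=0$ the claim is part of the definition of $\Omega_\eps$. Let $n\ge1$, and let $\varphi_j^{n'}$ be the coefficients of the formal series $\varphi+\sum_{j<i\le J}G_i*\oPhi_J[\varphi]$. For $n'<n$, the induction hypothesis and \eqref{eq:kernels} give
\[
\delta^{n'}[\varphi_j^{n'}]_{j,r}\lesssim\mathbf 1_{n'=0}\,A+\sum_{i>j}2^{-(i-j)/2}A_{n'}\lesssim Aq^{n'}
\]
on the relevant time range. By \eqref{eq:semigroup},
\[
\oPhi_J^n[\varphi]=\oPhi_j^{n,0}+\bigl(\E\Phi_j^{n,0}-\E\Phi_J^{n,0}\bigr)+\sum\Phi_j^{n_0,m}(\varphi_j^{n_1},\dots,\varphi_j^{n_m})\;,
\]
where the sum is over $n_0\ge1$, $1\le m\le n_0+1$ and $n_0+\dots+n_m=n$. In particular $n_1,\dots,n_m<n$. By \eqref{eq:b3}, the difference of expectations is $O(2^{-3j/2}L^{n\rho})$. After testing against $\psi^j_z$ and multiplying by $\delta^n$, each of the other terms is bounded, using \eqref{eq:local}, by a constant times
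\[
2^{-3j/2}\eps^{-\nu}(\delta L^\rho)^{n_0}A^{n_0+1}q^{n-n_0}\le2^{-3j/2}Aq^n\;,
\]
with $n_0=n$ for the term $\oPhi_j^{n,0}$. This is the first bound in \eqref{eq:claim}. The second follows in the same way, taking $j=0$ and using (P3) in place of \eqref{eq:local}.

Now write $K_J=\sum_{j\le J}G_j$. We use \eqref{eq:kernels} and the first bound in \eqref{eq:claim} for $j\ge1$, and the second bound for $j=0$. This gives $|w-\varphi|\lesssim L^{1/2}\sum_nA_n\lesssim B$. Writing $w=\sum_{n\le M}\delta^nw^n$, it also gives
\begin{equation}\label{eq:wn}
\delta^n|\partial^\beta w^n|\lesssim Aq^n\;,\qquad1\le|\beta|\le2\;.
\end{equation}
The same holds for $\bar w$, which proves \eqref{eq:a1}.

The first bound in \eqref{eq:a2} is \eqref{eq:claim} with $j=J$. In $f-\bar f$ the terms with $n=0$ cancel. If $\alpha=\frac16$, the pathwise form of \eqref{eq:b2} gives $|f-\bar f|\lesssim L^{-5/3}Aq$. If $\alpha>\frac16$, then \eqref{eq:claim} gives $|f-\bar f|\lesssim L^{-3/2}Aq$. In both cases our choice of $\kappa$ makes this $O(\eps^{2\kappa}BL^{-2})=O(B\eps^2)$.

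For \eqref{eq:a3}, fix $z$. Replace $\delta$ by a complex number $\zeta$, both in \eqref{eq:Phi} and in $w=\sum_n\delta^nw^n$, and call the resulting value of $\Phi[w](z)$ by the name $g(\zeta)$. On the disc $|\zeta|\le\delta/q$, the derivatives of $\sum_n\zeta^nw^n$ of order one and two are $O(A)$ by \eqref{eq:wn}, and $|\zeta|A\le\eps^\nu L^{-\rho}=o(1)$. So $g$ is holomorphic and $O(A)$ on this disc. By \eqref{eq:def}, its Taylor coefficients of order $n\le M$ are $\Phi^n_J[\varphi](z)$. Cauchy's estimate yields
\[
\Phi[w]=\sum_{n\le M}\delta^n\Phi_J^n[\varphi]+O(Aq^{M+1})\;.
\]
On the other hand, \eqref{eq:ansatz} gives $\CL W=\CL\varphi-f+\sum_{n\le M}\delta^n\Phi_J^n[\varphi]$. Since $\m=\delta c$, we have $\CN[W]=\Phi[w]$, and the first identity in \eqref{eq:a3} follows from \eqref{eq:numbers}. The second is proved in the same way, using $\bar\Phi[\bar W]=\bar\Phi[\bar w]$.
\end{proof}

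\subsection{The large scales}

In view of \eqref{eq:a3}, we want $\CL\varphi$ to be close to $f$. Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. We define $\varphi$ by $\varphi(t,\cdot)=\varphi_0$ for $t\le0$ and
\begin{equation}\label{eq:phi}
\CL\varphi(t,x)=\vartheta(t/L^2)\,f(t-1,x)-\bigl(1-\vartheta(t/L^2)\bigr)\varphi_0''(x)\;,
\end{equation}
where $f$ is given in terms of $\varphi$ by \eqref{eq:ansatz}. By (P2), $f(t-1,\cdot)$ depends only on the values of $\varphi$ up to time $t-1$. So \eqref{eq:phi} is a linear heat equation on each successive unit time interval, and it has a unique global smooth solution.

\begin{proposition}\label{prop:approx}
On $\Omega_\eps$, one has $[\varphi]_{J,r;\{t\le\tau\}}\le A$ and
\begin{align}
|\CL W-\CN[W]|&\lesssim B\bigl(\eps^2+L^{-2}\mathbf 1_{t\le L^2}\bigr)&&\text{for }|t|\le\tau\;,\label{eq:res}\\
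|W-(\m-\bar\m)t-k|&\lesssim B&&\text{for }0\le t\le\tau\;.\label{eq:Wk}
\end{align}
\end{proposition}

\begin{proof}
We show by induction over integers $t_0\in[0,\tau]$ that $[\varphi]_{J,r;\{t\le t_0\}}\le A$. For $t_0=0$ this holds because $[\varphi_0]_{J,r}\lesssim(\eps L)^{1/2}$. Assume it for some $t_0$. None of the implicit constants below depends on $t_0$.

By \eqref{eq:a2}, \eqref{eq:phi} and $|\partial_x^l\varphi_0|\lesssim\eps^{l-1/2}\le BL^{-l}$ for $l\ge1$, we have
\begin{equation}\label{eq:Lphi}
|\partial^\beta\CL\varphi|\lesssim BL^{-2-|\beta|_\s}\qquad\text{for }t\le t_0+1\;.
\end{equation}
For $L^2\le t\le t_0$ we also have $|\CL\varphi-f|\le\sup|\partial_tf|\lesssim BL^{-4}\le B\eps^2$. By \eqref{eq:a2} and \eqref{eq:a3}, both $\CL W-\CN[W]$ and $\CL\bar W-\bar\Phi[\bar W]$ therefore satisfy the bound \eqref{eq:res} up to time $t_0$. The integral of this bound over $[0,\tau]$ is $O(B)$.

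The difference $\bar W-k$ solves a linear parabolic equation with no term of order zero and with source $\CL\bar W-\bar\Phi[\bar W]$. At time $0$ it is $O(B)$ by \eqref{eq:a1}. The maximum principle gives $|\bar W-k|\lesssim B$, and so
\begin{equation}\label{eq:phik}
|\varphi+\bar\m\,t-k|\lesssim B\qquad\text{for }0\le t\le t_0\;.
\end{equation}

We use this to improve the bound on $\varphi$. Let $0\le t\le t_0+1$, let $s=t-L^2\le t_0$, and let $P$ denote the heat semigroup. Then
\[
\varphi(t)=P_{L^2}\varphi(s)+\int_s^tP_{t-t'}\,\CL\varphi(t')\,dt'\;.
\]
By \eqref{eq:Lphi}, the $l$-th spatial derivative of the integral is $O(BL^{-l})$. For $l\ge1$ the same is true of the first term. If $s\le0$ this is clear. If $s>0$, we use \eqref{eq:phik} and the bound $|k(s,x)-k(s,x')|\le\eps^{-\nu-1/10}|x-x'|^{2/5}$, which holds on $\Omega_\eps$. They give
\[
|\partial_x^lP_{L^2}\varphi(s)|\lesssim L^{-l}\bigl(B+\eps^{-\nu}(\eps L)^{-1/10}L^{1/2}\bigr)\lesssim BL^{-l}\;,
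\]
because $\nu+\kappa/10\le\kappa/8-\nu$. Time derivatives are then controlled by $\partial_t\varphi=\partial_x^2\varphi+\CL\varphi$ and \eqref{eq:Lphi}. Altogether,
\[
[\varphi]_{J,r;\{t\le t_0+1\}}\lesssim BL^{-1/2}=\eps^\nu A\;.
\]
For small $\eps$ the left-hand side is thus at most $A$, which closes the induction.

Taking $t_0=\tau$ above gives \eqref{eq:res}. Combining \eqref{eq:phik} with \eqref{eq:a1} gives \eqref{eq:Wk}.
\end{proof}

\section{Convergence to the KPZ equation}\label{sec:conv}

We define the velocity by
\[
V_\eps^{-1}=1-\delta(\m-\bar\m+v_\eps)\;.
\]
It does not depend on $h^0$ or $t_\star$. By Lemma~\ref{lem:c} and Theorem~\ref{thm:HS}, $V_\eps=1+\delta^2(b+o(1))$. The following result compares \eqref{eq:qEW} with \eqref{eq:k}, both driven by the same realisation of the environment.

\begin{theorem}\label{thm:main}
Let $\alpha\ge\frac16$ and let $h^0_\eps=h^0$ be smooth. For every $t_\star>0$, with probability tending to one as $\eps\to0$,
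\[
\sup_{[0,t_\star]\times\T}|h_\eps-k_\eps|\le\eps^{\kappa/3}\;.
\]
\end{theorem}

We first deduce the results announced in the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:KPZ} and~\ref{thm:EW}]
Given $\gamma>0$, choose a smooth function $g$ such that $h^0$ and $h^0_\eps$ lie between $g$ and $g+\gamma$ for small $\eps$. Let $k_\eps$ be started from $g$, so that the one started from $g+\gamma$ is $k_\eps+\gamma$. We apply the comparison principle for \eqref{eq:qEW} and Theorem~\ref{thm:main} for these two initial states. With probability tending to one,
\[
k_\eps-\eps^{\kappa/3}\le h_\eps\le k_\eps+\gamma+\eps^{\kappa/3}\qquad\text{on }[0,t_\star]\times\T\;.
\]
By Theorem~\ref{thm:HS}, $k_\eps$ converges in law to the solution of the limiting equation started from $g$. This solution is within $\gamma$ of the one started from $h^0$ with the same noise. Since $\gamma$ is arbitrary, $h_\eps$ converges in law as claimed. The statements about $\lambda$ are proved in Lemma~\ref{lem:sign}.
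\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on $\Omega_\eps$ and apply Lemma~\ref{lem:comparison} to $W$, with $I=[-\tau,\tau]$ and $t_0=t_\star\eps^{-2}$. By \eqref{eq:a1}, $\delta|\partial_tW|\lesssim\delta A=o(1)$. Since $|\m|\lesssim\delta\le\eps^{1/6}$ and $|\partial_t\varphi|\le AL^{-3/2}\le\eps$, we have for $y\in I$
\begin{equation}\label{eq:Wsize}
|W(y,x)-\varphi_0(x)|\lesssim B+\eps^{1/6}|y|\;,\qquad|T(y,x)-y|\lesssim\eps^{-1/3}+\eps^{1/3}|y|\;.
\end{equation}
The initial state $u(0,x)=\delta\varphi_0(x)$ is $O(\eps^{-1/3})$. Hence
\[
|T(u(0,x),x)|=\delta\,|\varphi_0(x)-W(u(0,x),x)|\lesssim\delta B\;.
\]
Take
\[
e(t)=C_1\delta B\bigl(\eps^2+L^{-2}\mathbf 1_{t\le3L^2}\bigr)\;,\qquad\theta=C_2\delta B\;,
\]
with $C_1$ and then $C_2$ large enough, so that the third condition of the lemma holds. Note that $\theta\le L^2$. The first condition follows from \eqref{eq:Wsize}. The second follows from \eqref{eq:res}, since $T(y,x)\le2L^2$ whenever $y\le L^2$.

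We conclude that, for $t\le t_0$, the value $u=u(t,x)$ lies in $I$ and satisfies
\begin{equation}\label{eq:final}
u-\delta W(u,x)=t+O(\delta B)\;.
\end{equation}
Together with \eqref{eq:Wsize}, this shows that $u\ge-O(\eps^{-1/3})$ and $\eps^2|u-t|\lesssim\eps^{1/3}$. Extend $k_\eps$ to negative times by $h^0$. For $-O(\eps^{-1/3})\le y\le\tau$ we then have
\[
W(y,x)=(\m-\bar\m+v_\eps)\,y+\eps^{-1/2}k_\eps(\eps^2y,\eps x)+O(B)\;.
\]
This is \eqref{eq:Wk} for $y\ge0$, and follows from \eqref{eq:Wsize} for $y<0$. Inserting it into \eqref{eq:final} and using the definition of $V_\eps$, we obtain
\[
h_\eps(\eps^2t,\eps x)=V_\eps\,k_\eps(\eps^2u,\eps x)+O(\eps^{1/2}B)\;.
\]
The norm of $k_\eps$ in $\mathcal C_\s^{2/5}$ is at most $\eps^{-\nu}$. Replacing $V_\eps$ by $1$ and $\eps^2u$ by $\eps^2t$ therefore costs $O(\eps^{1/15-\nu})$. By \eqref{eq:numbers}, $\eps^{1/2}B\le\eps^{3\kappa/8}$. Both errors are $o(\eps^{\kappa/3})$.
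\end{proof}

\appendix

\section{Computation of the constants}\label{app:const}

The first lemma uses only the definition \eqref{eq:def}. We write $\partial_t$ for the derivative of $C$ in its first variable.

\begin{lemma}\label{lem:constants}
As $j\to\infty$, one has $\E\Phi_j^{1,0}\to b$ and $\E\Phi_j^{3,2}(\X,\X)\to\lambda$, and neither expectation depends on $c$. Moreover, $\E\Phi_j^{n,2}(\X,\X)=0$ and $\bar\Phi_j^{n,m}=0$ for $n\in\{1,2\}$, and $\bar\Phi_j^{3,2}(\X,\X)=\bar\lambda$.
\end{lemma}

\begin{proof}
The claims about $\bar\Phi$ follow from $\bar\Phi_j^3[\varphi]=\bar\lambda(\partial_x\varphi+\partial_xK_j*\eta)^2$ and the absence of terms of order $\delta$ and $\delta^2$ in \eqref{eq:Phi}.

For $\Phi$, let $K=K_j$ and $\varphi=p\X$ with $p\in\R$, and set $\chi^n=K*\Phi_j^n[p\X]$. These fields are stationary. The field $\eta$ is centred, and the last term of $\Phi$ in \eqref{eq:Phi} is the time derivative of a stationary field. Hence
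\[
\E\Phi_j^n[p\X]=-\E\bigl[\eta\,\partial_t\chi^{n-1}\bigr]\;,\qquad n\ge1\;.
\]
Expanding \eqref{eq:def}, we find $\chi^0=K*\eta$ and
\begin{align*}
\Phi_j^1[p\X]&=-\eta\,\partial_t\chi^0+\partial_t(p+\partial_x\chi^0)^2\;,\\
\Phi_j^2[p\X]&=-\eta\,(c+\partial_t\chi^1)+\partial_t\bigl(2(p+\partial_x\chi^0)\,\partial_x\chi^1+(p+\partial_x\chi^0)^2\,\partial_t\chi^0\bigr)\;.
\end{align*}
So $\chi^0$ does not depend on $p$, and $\chi^1$ is affine in $p$ with linear part $2p\,K*K*\partial_t\partial_x\eta$. This gives $\E\Phi_j^{n,2}(\X,\X)=0$ for $n=1,2$. The coefficient of $p^2$ in $\partial_t\chi^2$ is
\[
4K^{*3}*\partial_t^3\partial_x^2\eta+K^{*2}*\partial_t^3\eta\;.
\]
Since $\E[\eta\,(H*\partial^\beta\eta)]=(-1)^{|\beta|}\int H\,\partial^\beta C$ for any integrable kernel $H$, we obtain
\[
\E\Phi_j^{1,0}=\int K\,\partial_tC\;,\qquad
\E\Phi_j^{3,2}(\X,\X)=\int\bigl(4K^{*3}\,\partial_t^3\partial_x^2C+K^{*2}\,\partial_t^3C\bigr)\;.
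\]
The function $C$ is smooth with compact support, and $0\le K_j\le G$ with $K_j\to G$. By dominated convergence we may replace $K$ by $G$ in the limit. The first integral then becomes $b$. Since $G^{*2}=tG$ and $G^{*3}=\frac12t^2G$, the second becomes
\[
\int\bigl(2t^2\partial_x^2G+tG\bigr)\,\partial_t^3C=\frac12\int x^2G\,\partial_t^3C=\lambda\;.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sign}
The constant $\lambda$ in \eqref{eq:constants} is a real analytic function of $F\in(0,\infty)$, and $\lambda=6F^{-3}\E|\partial_x\eta(0)|^2+O(F^{-4})$ as $F\to\infty$, with $\E|\partial_x\eta(0)|^2>0$. In particular, its zeros are isolated.
\end{lemma}

\begin{proof}
Let $g=\partial_y^3C$. Then $\lambda=(2F)^{-1}\iint x^2G(t/F,x)\,g(t,x)\,dx\,dt$, which extends holomorphically to $\operatorname{Re}F>0$.

Since $g$ is even in $x$, we have $g(y,x)=g(y,0)+\frac12x^2\partial_x^2g(y,0)+O(x^4)$, and all terms vanish for $|y|>R$. The second, fourth and sixth moments of $G(t,\cdot)$ are $2t$, $12t^2$ and $120t^3$. Hence
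\[
\lambda=F^{-2}\int_0^\infty y\,g(y,0)\,dy+3F^{-3}\int_0^\infty y^2\,\partial_x^2g(y,0)\,dy+O(F^{-4})\;.
\]
Integrating by parts, the first integral equals $\partial_yC(0)=0$, and the second equals $-2\partial_x^2C(0)=2\,\E|\partial_x\eta(0)|^2$. If this vanished, $\eta$ would not depend on $x$. By the finite range of dependence it would then be zero, contradicting $\int C>0$.
\end{proof}

\section{Index of notation}\label{app:index}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Description & Defined in\\
\midrule
$\CL$, $\CN$ & Heat operator, nonlinearity for the arrival time & \eqref{eq:N}\\
$\Phi$, $\bar\Phi$ & Forces of the qEW and KPZ models & \eqref{eq:Phi}\\
$K_j$, $G_j$, $\Psi_j$ & Kernels at scale $2^j$ & Section 3.1\\
$\Phi_j^{n,m}$, $\oPhi_j^{n,m}$ & Effective force, without and with centring & Section 3.1\\
$[\,\cdot\,]_{j,r}$, $\|\cdot\|_{j,r,z}$ & Norms of frozen fields and of forces & Sections 1.4, 3.2\\
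$k$, $k_\eps$, $v_\eps$ & KPZ approximation, its rescaling and velocity & \eqref{eq:k}, Theorem~\ref{thm:HS}\\
$L$, $A$, $B$, $q$ & Final scale, size of $\varphi$, error, expansion parameter & Section 4.1\\
$\m$, $\bar\m$, $\Omega_\eps$ & Mean forces and the good event & Section 4.1\\
$w$, $W$, $f$ & Approximate solution and large-scale force & \eqref{eq:ansatz}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
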